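# Diagonal coinvariants and weight-one syzygies in higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a smooth curve, the weight-one syzygies $K_{p,1}(X,B;L)$ vanish for sufficiently positive $L$ exactly when $B$ is $p$-very ample. L. Ein and R. Lazarsfeld asked for the corresponding condition in higher dimension. We give a necessary and sufficient condition on every smooth complex projective variety, in terms of the generalized diagonal coinvariants of the symmetric group. We deduce that in every dimension $d\ge3$ there is a $3$-very ample $B$ for which $K_{3,1}$ does not vanish. For $p=2$, we show that the missing condition is that the second fundamental form generates all quintics. Finally, the same method proves C. Raicu's conjecture on minors of catalecticant matrices.

## 1. Introduction

Koszul cohomology was developed by M. Green [Gr] to study the equations of projective varieties and the relations among them. Let $X$ be a smooth connected complex projective variety of dimension $d\geq1$, and let $B$ and $L$ be line bundles on $X$. The space $K_{p,1}(X,B;L)$ of *weight-one syzygies* is the homology of
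$$\Lambda^{p+1}H^0(L)\otimes H^0(B)\to\Lambda^{p}H^0(L)\otimes H^0(B\otimes L)\to\Lambda^{p-1}H^0(L)\otimes H^0(B\otimes L^{2}).\tag{1}$$
Throughout, $p\ge1$ and $L_m:=H^{m}\otimes P$, where $H$ is ample and $P$ is any line bundle.

For curves, L. Ein and R. Lazarsfeld proved that $K_{p,1}(X,B;L_m)=0$ for $m\gg0$ if and only if $B$ is $p$-very ample [EL1]. The case $B=K_X$ is the gonality conjecture of M. Green and R. Lazarsfeld. The problem of finding the exact condition in higher dimension is raised in [EL2] and [ELY].

L. Ein, R. Lazarsfeld and D. Yang showed that $p$-jet very ampleness is sufficient [ELY], and D. Agostini showed that $p$-very ampleness is necessary [Ag]. On surfaces the latter condition is also sufficient. This is due to D. Agostini for $p\le3$, and to D. Choi, J. Lacini, J. Park and J. Sheridan in general [CLPS]. To our knowledge, the problem has remained open for $d\ge3$ and $p\ge2$, with $p$-very ampleness as the answer suggested by all known cases. The proofs for surfaces use Hilbert schemes of points, whose good properties do not persist in higher dimension, see [Le, Er].

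We determine the exact condition in all dimensions, and we show that it differs from $p$-very ampleness in every dimension $d\geq 3$.

Our tool is the space of *generalized diagonal coinvariants* of A. Garsia and M. Haiman [GH]. In his work on $q,t$-Fuß-Catalan numbers, C. Stump combined the determinantal idempotent with Nakayama's Lemma to identify an isotypic component of this space with a space of minimal generators [St, Section 3.2]. We apply his argument to both $\mathcal S_n$ and $\mathcal S_{n-1}$, in $d$ sets of variables. The two resulting components describe the local minimal generators of the first term of (1) and of the cycles in its middle term. The study of (1) on products and symmetric products of $X$ is not new; there we follow [Gr, ELY, Ag].

The sections have the following contents.

Section 2 collects what we need about syzygies and alternating polynomials.

In Section 3, we prove the vanishing criterion (Theorem 3.4) and make it explicit for $p=2$ (Theorem 3.7). It follows that $2$-very ampleness is sufficient precisely in dimensions $d\le4$, and that no fixed order of very ampleness forces $K_{2,1}$ to vanish in all dimensions (Corollary 3.9). We then construct $3$-very ample bundles with $K_{3,1}\neq0$ in every dimension $d\ge3$ (Theorem 3.10).

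In Section 4, we apply a homogeneous form of the same argument to catalecticant matrices (Theorem 4.1).

## 2. Background on syzygies and alternating polynomials

The bundle $B$ is *$p$-very ample* if $H^0(B)\to H^0(B|_\xi)$ is onto for every subscheme $\xi\subset X$ of length $p+1$. It is *$p$-jet very ample* if $H^0(B)\to\bigoplus_i B/\mathfrak m_{o_i}^{n_i}B$ is onto for all distinct points $o_i$ and positive integers $n_i$ with $\sum n_i=p+1$.

Let $R=\bigoplus R_i=\mathbb C[x_1,\dots,x_d]$ and $\mathfrak m=\langle x_1,\dots,x_d\rangle$. We regard $S:=R^{\otimes n}$ as the ring of polynomials in $n$ points $z_1,\dots,z_n\in\mathbb C^d$, permuted by $\mathcal S_n$. Let $T:=S^{\mathcal S_n}$, and let $T_+$ be its ideal of elements without constant term. By a theorem of H. Weyl [We], the algebra $T$ is generated by the *power sums*
$$\mathsf p(g):=g(z_1)+\dots+g(z_n),\qquad g\in\mathfrak m .$$

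We identify $\Lambda^nR$ with the space $A_n\subset S$ of *alternating polynomials* by $g_1\wedge\dots\wedge g_n=\det(g_j(z_i))$. Then
$$\mathsf p(g)\,(g_1\wedge\dots\wedge g_n)=\sum_j g_1\wedge\dots\wedge gg_j\wedge\dots\wedge g_n.\tag{2}$$

By Laplace expansion, restriction to $z_k=z_{k+1}$ is the Koszul differential $\partial:\Lambda^kR\otimes R\to\Lambda^{k-1}R\otimes R$,
$$\partial(g_1\wedge\dots\wedge g_k\otimes r)=\sum_j(-1)^{k-j}g_1\wedge\dots\widehat{g_j}\dots\wedge g_k\otimes g_jr .$$
This complex is exact, because $a\otimes r\mapsto (a\wedge1)\otimes r$ is a contracting homotopy.

For $f\in S$ and $r\in R$ write $f\cdot r:=f\,r(z_n)$. Products of subspaces always denote linear spans. Set
$$M_n:=A_n\cdot R=\partial(\Lambda^nR\otimes R).$$
Exactness gives two more descriptions of this $T$-module:
$$M_n=\{f\in S: f\text{ is alternating in }z_1,\dots,z_{n-1}\text{ and vanishes on }z_k=z_n\text{ for all }k<n\},\tag{3}$$
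$$M_n\cong(\Lambda^nR\otimes R)\big/\partial(\Lambda^{n+1}R\otimes R).\tag{4}$$

Let $\mathcal A:=SA_n$ and $\mathcal I:=ST_+$, and let $\epsilon$ be the sign representation. We use the second of the spaces of generalized diagonal coinvariants from [GH, St],
$$DR^{(2)}_n:=(\mathcal A/\mathcal A\mathcal I)\otimes\epsilon .$$
These references treat $d=2$; we allow any $d$.

## 3. Weight-one syzygies in arbitrary dimension

### 3.1. Two components of the generalized diagonal coinvariants

**Definition 3.1.** Let $\mathcal S_{n-1}$ be the stabilizer of $z_n$. Set
$$\overline A_n:=\big(DR^{(2)}_n\big)^{\mathcal S_n}\ \subseteq\ \overline M_n:=\big(DR_n^{(2)}\big)^{\mathcal S_{n-1}} .$$
The product $f\cdot r$ makes $\overline M_n$ a graded $R$-module.

**Proposition 3.2.** *We have $\overline A_n=A_n/T_+A_n$ and $\overline M_n=M_n/T_+M_n$. Moreover, $\overline M_n=\overline A_n\cdot R$ and $\overline M_n\cdot\mathfrak m^n=0$.*

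*Proof.* We argue as in [St, Section 3.2]. Let $G$ be $\mathcal S_n$ or $\mathcal S_{n-1}$, with trivial idempotent $\mathbf e$ and sign idempotent $\mathbf e_\epsilon$. For $f\in S$ and $a\in A_n$ we have $\mathbf e_\epsilon(fa)=\mathbf e(f)a$. Hence
$$\big(DR_n^{(2)}\big)^G=\mathbf e_\epsilon(\mathcal A)/\mathbf e_\epsilon(\mathcal{AI})=S^GA_n\big/T_+S^GA_n .$$
For $G=\mathcal S_n$ we have $S^GA_n=A_n$. A power sum in the first $n-1$ points equals $\mathsf p(g)-g(z_n)$, so Weyl's theorem gives $S^{\mathcal S_{n-1}}=T\cdot R$. Thus $S^{\mathcal S_{n-1}}A_n=M_n$, which proves the first three equalities.

For $a\in R_1$, expanding $\prod_{i=1}^n(a(z_n)-a(z_i))=0$ shows that $a(z_n)^n\in\mathcal I$. The powers $a^n$ generate $\mathfrak m^n$, and the last equality follows. ∎

**Note.** By Nakayama's Lemma, $\overline A_n$ and $\overline M_n$ are the spaces of minimal generators of the finite $T$-modules $A_n$ and $M_n$. They are finite-dimensional and depend only on $n$ and $d$. For $d=2$, the bigraded Hilbert series of $\overline A_n$ is the $q,t$-Catalan number.

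The next lemma supplies linear forms on $\overline M_n$.

**Lemma 3.3.** *Let $C$ be a commutative algebra of dimension $n$, and let $\varphi:R\to C$ be a homomorphism with $\varphi(\mathfrak m)$ nilpotent. Then*
$$a\cdot r\longmapsto(\Lambda^n\varphi)(a)\otimes\varphi(r)$$
*defines a linear map $\overline M_n\to\Lambda^nC\otimes C$.*

*Proof.* Since $\Lambda^{n+1}C=0$, the map is defined on $M_n$ by (4). By (2), we have $(\Lambda^n\varphi)(\mathsf p(g)a)=\operatorname{tr}(\varphi(g))\,(\Lambda^n\varphi)(a)$, where the trace is that of multiplication on $C$. This trace is zero for $g\in\mathfrak m$, so the map kills $T_+M_n$. ∎

### 3.2. The vanishing criterion

Let $\zeta=n_1o_1+\dots+n_ko_k$ be an effective zero-cycle on $X$, with distinct points $o_i$. Choose local coordinates and a trivialization of $B$ at each $o_i$. A section $s\in H^0(B)$ then has jets $j_i(s)\in R/\mathfrak m^{n_i}$. Define
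$$\mu_\zeta:\ \overline A_{n_1}\otimes\dots\otimes\overline A_{n_k}\otimes H^0(B)\longrightarrow\bigoplus_{i=1}^k\overline A_{n_1}\otimes\dots\otimes\overline M_{n_i}\otimes\dots\otimes\overline A_{n_k}$$
by letting the $i$-th component of $\mu_\zeta(a_1\otimes\dots\otimes a_k\otimes s)$ be $a_1\otimes\dots\otimes (a_i\cdot j_i(s))\otimes\dots\otimes a_k$.

**Theorem 3.4.** *If $\mu_\zeta$ is onto for every effective zero-cycle $\zeta$ of degree $p+1$, then $K_{p,1}(X,B;L_m)=0$ for all $m\gg0$. Otherwise, $K_{p,1}(X,B;L_m)\ne0$ for all $m\gg0$.*

*Proof.* Set $n=p+1$, and let $\pi:X^n\to X^{(n)}$ be the quotient by $\mathcal S_n$. For a line bundle $L$, the equivariant bundle $L^{\boxtimes n}$ descends to a line bundle $L^{(n)}$. We have $L_m^{(n)}=(H^{(n)})^m\otimes P^{(n)}$, and $H^{(n)}$ is ample.

Let $\mathscr A\subset\pi_*\mathcal O_{X^n}$ be the sheaf of alternating functions. Let $\mathscr M\subset\pi_*\mathrm{pr}_n^*B$ be the sheaf of sections satisfying the conditions in (3). Both are coherent. Multiplication by $s(z_n)$ defines a map
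$$\mu:\mathscr A\otimes H^0(B)\to\mathscr M .$$
By the Künneth formula, $H^0(\mathscr A\otimes L^{(n)})=\Lambda^nH^0(L)$. The second map in (1) is restriction to $z_{n-1}=z_n$, so its kernel is $H^0(\mathscr M\otimes L^{(n)})$. The first map in (1) is induced by $\mu$.

Serre vanishing for the kernel and the image of $\mu$ now gives
$$K_{p,1}(X,B;L_m)=H^0\big(\operatorname{coker}\mu\otimes L_m^{(n)}\big)\qquad\text{for }m\gg0 .$$
The sheaf on the right is globally generated for $m\gg0$. So this space is zero if and only if $\mu$ is onto. By Nakayama's Lemma, it remains to identify the fibre of $\mu$ at $\zeta\in X^{(n)}$ with $\mu_\zeta$.

The completion at $\zeta$ of a direct image under $\pi$ is the product of the completions at the points of $\pi^{-1}(\zeta)$. Completion commutes with kernels and with isotypic components. The group $\mathcal S_n$ is transitive on $\pi^{-1}(\zeta)$, with stabilizer $\prod\mathcal S_{n_i}$. Hence $\widehat{\mathcal O}_\zeta$ is the completion at the origin of $\bigotimes_i(R^{\otimes n_i})^{\mathcal S_{n_i}}$, and $\widehat{\mathscr A}_\zeta$ is the completion of $\bigotimes_iA_{n_i}$.

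The group $\mathcal S_{n-1}$ has $k$ orbits on $\pi^{-1}(\zeta)$, the $i$-th being given by $z_n=o_i$. Near a point of this orbit, only the $z_l$ located at $o_i$ can meet $z_n$. By (3), the orbit therefore contributes to $\widehat{\mathscr M}_\zeta$ the completion of $A_{n_1}\otimes\dots\otimes M_{n_i}\otimes\dots\otimes A_{n_k}$. The corresponding component of $\mu$ multiplies the $i$-th factor by the Taylor series of $s$ at $o_i$.

Reducing modulo the maximal ideal of $\widehat{\mathcal O}_\zeta$ and applying Proposition 3.2 gives $\mu_\zeta$. ∎

The two known general results follow at once.

**Corollary 3.5** (L. Ein, R. Lazarsfeld, D. Yang; D. Agostini). *For the vanishing of $K_{p,1}(X,B;L_m)$ with $m\gg0$, it is sufficient that $B$ is $p$-jet very ample and necessary that $B$ is $p$-very ample.*

*Proof.* If the jet map $(j_1,\dots,j_k)$ is onto, then so is $\mu_\zeta$, by Proposition 3.2.

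For necessity, let $\xi=\bigsqcup\operatorname{Spec}C_i$ be a subscheme with cycle $\zeta$. Lemma 3.3 maps the target of $\mu_\zeta$ onto $(\bigotimes_i\Lambda^{n_i}C_i)\otimes\bigoplus_iC_i$. The first factor is a line. The image of $\mu_\zeta$ goes to the tensor product of this line with the image of $H^0(B)$. So $H^0(B)\to\bigoplus_iC_i$ is onto if $\mu_\zeta$ is. ∎

### 3.3. Complete intersections with prescribed jets

Call a subspace $W\subset R/\mathfrak m^n$ *generating* if $\overline A_n\cdot W=\overline M_n$. Call it *separating* if it maps onto every quotient algebra of $R/\mathfrak m^n$ of dimension at most $n$. For $\zeta=n\,o$, the map $\mu_\zeta$ is onto exactly when the jets of $H^0(B)$ at $o$ form a generating subspace.

**Proposition 3.6.** *Let $n\ge2$.*

1. *Let $W\subset R/\mathfrak m^n$ be separating and contain $R_0\oplus R_1$. Then there are a smooth $d$-dimensional complete intersection $X\subset\mathbb P^N$ and a point $o\in X$ such that $\mathcal O_X(1)$ is $(n-1)$-very ample and its space of jets at $o$, in suitable coordinates and trivialization, is $W$.*
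2. *There is a constant $c_n$ such that, for every $d$, some smooth $d$-dimensional complete intersection $X\subset\mathbb P^{nd+c_n}$ has $(n-1)$-very ample $\mathcal O_X(1)$.*

*Proof.* In case 1, put $w=\dim W$. The space $W$ embeds $\Gamma:=\operatorname{Spec}R/\mathfrak m^n$ in $\Pi:=\mathbb P^{w-1}$. Let $o$ be its support. In case 2, put $w=0$ and $\Gamma=\Pi=\emptyset$. View $\Pi$ as a linear subspace of $\mathbb P^N$, with $N\ge w+n$.

Call a subscheme $\xi\subset\mathbb P^N\setminus\Gamma$ of length $\ell$, $1\le\ell\le n$, *special* if $\Pi\cup\xi$ lies in a linear space of dimension $w+\ell-2$. Such linear spaces depend on at most $(\ell-1)N$ parameters. Hence the special schemes of length $\ell$ form a family of dimension at most $(\ell-1)N+c$. Here $c$ is a bound for the dimensions of the Hilbert schemes $\operatorname{Hilb}^\ell(\mathbb P^{w+\ell-2})$, and it depends only on $n$ and $w$. Take $N>nd+c$.

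For large $e$, the sheaf $\mathcal I_\Gamma(e)$ is globally generated. Its sections also map onto $\mathcal O_\xi$ for every $\xi\subset\mathbb P^N\setminus\Gamma$ of length at most $n$. Indeed, choose a linear form $h$ that is invertible on $\xi$ and, in case 1, vanishes at $o$. Then the multiples of $h^n$ suffice once $e\ge2n-1$.

Let $X$ be cut out by $N-d$ general sections of $\mathcal I_\Gamma(e)$. Containing a given $\xi$ imposes $\ell(N-d)>(\ell-1)N+c$ linear conditions on these sections. So $X$ contains no special scheme.

By Bertini's theorem, $X$ is smooth away from $\Gamma$. It is smooth at $o$ because $\Gamma$ has embedding dimension $d$. Comparing lengths gives $\mathcal O_X/\mathfrak m_o^n=\mathcal O_\Gamma$. A complete intersection of positive dimension is connected and linearly normal. Therefore the jets of $H^0(\mathcal O_X(1))$ at $o$ form exactly $W$.

Finally, write a subscheme of $X$ of length $n$ as $\xi_0\sqcup\xi$, where $\xi_0$ is the part supported at $o$. Then $\xi_0\subset\Gamma$, so the linear forms map onto $\mathcal O_{\xi_0}$ because $W$ is separating. As $\xi$ is not special, the linear forms vanishing on $\Pi$ map onto $\mathcal O_\xi$. Hence the linear forms map onto $\mathcal O_{\xi_0}\oplus\mathcal O_\xi$. ∎

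### 3.4. The second syzygies

For very ample $B$, the *second fundamental form* at $o\in X$ is the space $\mathrm{II}_o\subset R_2$ of quadratic terms of the sections that vanish to order at least two at $o$.

**Theorem 3.7.** *We have $K_{2,1}(X,B;L_m)=0$ for $m\gg0$ if and only if $B$ is $2$-very ample and*
$$R_3\,\mathrm{II}_o=R_5\qquad\text{for all }o\in X .$$

The necessity of the last condition is a case of a statement about all $p$.

**Lemma 3.8.** *Let $W_p\subset R_p$ and $\nu=\binom{p+1}2$. If $R_0\oplus\dots\oplus R_{p-1}\oplus W_p\subset R/\mathfrak m^{p+1}$ is generating, then $R_\nu W_p=R_{\nu+p}$.*

*Proof.* For $u\in\mathbb C^d$, define $\varphi:R\to\mathbb C[t]/t^{p+1}$ by $g\mapsto g(ut)$. Write
$$(\Lambda^{p+1}\varphi)(a)=\alpha(a)(u)\;1\wedge t\wedge\dots\wedge t^p .$$
On a wedge of homogeneous forms, $\alpha$ is zero unless their degrees are $0,1,\dots,p$. In that case it is their product, up to sign. Thus $\alpha(A_{p+1})=R_\nu$.

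Apply Lemma 3.3 for all $u$ and take the coefficient of $t^p$. This gives a surjection $\overline M_{p+1}\to R_{\nu+p}$ with $a\cdot r\mapsto\alpha(a)r_p$, where $r_p$ is the part of $r$ of degree $p$. The claim follows. ∎

*Proof of Theorem 3.7.* By Corollary 3.5, we may assume that $B$ is $2$-very ample.

Every linear form on $R/\mathfrak m^2$ factors through a quotient algebra of dimension at most $2$. So the jet map is onto for the cycles $o_1+o_2+o_3$ and $2o_1+o_2$, and hence so is $\mu_\zeta$.

For $\zeta=3o$, trivialize $B$ by a global section and use ratios of global sections as coordinates. The jets then form the space $W=R_0\oplus R_1\oplus\mathrm{II}_o$. If $W$ is generating, Lemma 3.8 gives $R_3\mathrm{II}_o=R_5$. For the converse we find generators of $\overline A_3$ and $\overline M_3$.

For $f,g,h\in\mathfrak m$, let $[g,h]$ be the class of $1\wedge g\wedge h$ in $\overline A_3$. Applying (2) to $\mathsf p(f)(1\wedge g\wedge h)$ gives
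$$f\wedge g\wedge h=[fh,g]-[fg,h]\qquad\text{in }\overline A_3 .$$
Summing over the cyclic permutations of $f,g,h$ shows that $f\wedge g\wedge h=0$. Hence $[fg,h]$ is symmetric in $f,g,h$.

For $k\in\mathfrak m$, the element $[fg,hk]=[fhk,g]$ is then symmetric in all four letters. It also equals $-[hk,fg]$, so it is zero. Thus $\overline A_3$ is spanned by the classes $[a,b]$ and $[a,bc]$ with $a,b,c\in R_1$. By Proposition 3.2, $\overline M_3$ lives in degrees $2,\dots,5$.

Now let $a,b,c,c'\in R_1$. The relation $\partial(1\wedge a\wedge b\wedge cc'\otimes r)$ from (4) reads
$$[a,b]\cdot cc'r=[a,cc']\cdot br-[b,cc']\cdot ar\qquad\text{in }\overline M_3 .$$
With $r=1$, it shows that $\overline A_3\cdot(R_0\oplus R_1)$ contains all elements of degree at most $4$.

With $r\in R_1$, the left-hand side is zero. So $[a,cc']\cdot br$ is symmetric in $a$ and $b$, and hence in all five linear forms. It therefore defines a surjection from $R_5$ onto the degree $5$ part of $\overline M_3$. This surjection sends $R_3\mathrm{II}_o$ into $\overline A_3\cdot\mathrm{II}_o$. Thus $W$ is generating if $R_3\mathrm{II}_o=R_5$, and Theorem 3.4 finishes the proof. ∎

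**Corollary 3.9.** *The following hold for all $m\gg0$.*

1. *If $d\le4$, then $K_{2,1}(X,B;L_m)=0$ if and only if $B$ is $2$-very ample.*
2. *If $p\ge2$ and $d\ge\frac{p(p+3)}{2(p-1)}$, then some $X$ of dimension $d$ carries a $p$-very ample $B$ with $K_{p,1}(X,B;L_m)\ne0$. For $p=2$, this covers all $d\ge5$.*
3. *For every $k\geq2$, some $X$ carries a $k$-very ample $B$ with $K_{2,1}(X,B;L_m)\neq0$.*

*Proof.* 1. If $B$ is $2$-very ample, then $R_0\oplus R_1\oplus\mathrm{II}_o$ maps onto $\mathbb C[t]/t^3$ under $g\mapsto g(ut)$, for every $u\ne0$. So $\mathrm{II}_o$ has no base point and contains a regular sequence of $d$ quadrics. Their ideal contains all forms of degree greater than $d$.

2. Let $W=R_0\oplus\dots\oplus R_{p-1}\oplus\operatorname{span}\{x_1^p,\dots,x_d^p\}$, and let $C$ be a quotient of $R/\mathfrak m^{p+1}$ of dimension at most $p+1$. Either $\mathfrak m^pC=0$, or $C\cong\mathbb C[t]/t^{p+1}$ and $1,x_i,\dots,x_i^p$ is a basis of $C$ for some $i$. So $W$ is separating.

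   By hypothesis, $(x_1\cdots x_d)^{p-1}$ has a divisor of degree $\nu+p$. This monomial is not in $\langle x_1^p,\dots,x_d^p\rangle$, so $W$ is not generating by Lemma 3.8. Now apply Proposition 3.6(1) and Theorem 3.4.

3. Take $X$ from Proposition 3.6(2) with $n=k+1$. Then $\dim\mathrm{II}_o\le kd+c_{k+1}$. For large $d$ we have $(kd+c_{k+1})\binom{d+2}3<\binom{d+4}5$, so $R_3\mathrm{II}_o\ne R_5$. ∎

### 3.5. The threefolds

The examples above start in dimension $5$. A finer obstruction reaches dimension $3$, which is the smallest possible by [EL1, CLPS].

**Theorem 3.10.** *For every $d\ge3$ there is a smooth complete intersection $X$ of dimension $d$ such that $B=\mathcal O_X(1)$ is $3$-very ample and*
$$K_{3,1}(X,B;L_m)\neq0\qquad\text{for all }m\gg0 .$$

We first construct the required jets for $d=3$. Let $u=(u_1,u_2,u_3)$, $v=(v_1,v_2,v_3)$ and $\lambda$ be variables, and consider the parabola
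$$\gamma(t)=ut+\lambda^{-1}vt^2 .$$
For $g\in R$ set $\beta(g):=\lambda\,[t^3]\,g(\gamma(t))$, where $[t^i]$ takes the coefficient of $t^i$. Then $\beta$ kills $R_0$, $R_1$ and $\mathfrak m^4$. On the remaining degrees,
$$\beta(x_ix_j)=s_{ij}:=u_iv_j+u_jv_i,\qquad\beta(g)=\lambda g(u)\quad\text{for }g\in R_3 .$$

Let $Q\subset\mathbb C[u,v,\lambda]$ be the ring of invariants of $\mathbb C^*$ acting with weights $1,-1,-3$ on $u,v,\lambda$. It has dimension $6$. It is Cohen–Macaulay, as is every invariant ring of a torus acting linearly on a polynomial ring [Ho]. We grade it by
$$Q_k=\bigoplus_{j=0}^kQ_{k,j},\qquad Q_{k,j}:=\operatorname{span}\{\lambda^ju^av^b:\ |a|=k+2j,\ |b|=k-j\}.$$

We have $\beta(R)\subset Q_1$. At a common zero of $\beta(R)$, either $u=0$ or $(v,\lambda)=0$. So the only common zero of $\beta(R)$ in $\operatorname{Spec}Q$ is the vertex. It follows that a general $6$-dimensional subspace $W'\subset R_2\oplus R_3$ is mapped by $\beta$ to the span of a homogeneous system of parameters of $Q$.

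Being general, $W'$ has a basis $x_ix_j+g_{ij}$, $i\le j$, with $g_{ij}=g_{ji}\in R_3$. Since $Q$ is Cohen–Macaulay, the six elements
$$y_{ij}:=s_{ij}+\lambda g_{ij}(u),\qquad i\le j,$$
form a regular sequence in $Q$. Let $Y$ be their span, and put
$$W:=R_0\oplus R_1\oplus W'\subset R/\mathfrak m^4 .$$

**Lemma 3.11.** *The subspace $W$ is separating.*

*Proof.* Let $C$ be a quotient of $R/\mathfrak m^4$ of dimension at most $4$, with maximal ideal $\mathfrak n$. Let $\psi$ be a linear form on $C$ that kills the image of $W$. We claim that $\psi$, viewed on $R$, is the value of $\beta$ at some point $(u,v,\lambda)\in\mathbb C^7$.

Suppose first that $\psi(\mathfrak n^3)=0$. The bilinear form $\psi(ab)$ on $R_1$ then factors through $\mathfrak n/\mathfrak n^2$. This space has dimension at most $2$ unless $\mathfrak n^2=0$. So the form has rank at most $2$, and its matrix is $(s_{ij})$ for suitable $u,v$. The claim holds with $\lambda=0$.

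Otherwise $C\cong\mathbb C[t]/t^4$ and $\lambda:=\psi(t^3)\ne0$. Replacing $t$ by a suitable $t+c_2t^2+c_3t^3$, we arrange that $\psi(t^2)=\psi(t)=0$. Since $\psi(1)=0$, we get $\psi=\lambda[t^3]$. Since $\psi(R_1)=0$, the images of the $x_i$ have no $t^3$-term, so they have the form $\gamma(t)$. This proves the claim.

All $y_{ij}$ vanish at the point found. They are a system of parameters, so all of $Q_1$ vanishes there. Hence $\psi=0$. ∎

**Lemma 3.12.** *The subspace $W$ is not generating.*

*Proof.* Define a linear map $\rho:Q\to\mathbb C[u,v]$ and a subspace $Z$ by
$$\rho(f):=\tfrac12\big(f(u,v,0)+f(v,u,0)\big),\qquad Z:=Q_2\cap\ker\rho .$$
Then $\rho(y_{ij}f)=s_{ij}\rho(f)$, and $Z$ contains $Q_{2,1}$ and $Q_{2,2}$. Let $\delta\in Q_3$ be the determinant of the symmetric $3\times3$ matrix $(y_{ij})$.

*Step 1: if $W$ is generating, then $\delta\in ZY$.* Define $\alpha$ on $A_4$ by
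$$\alpha(f_0\wedge\dots\wedge f_3):=\lambda^2\det\big([t^i]f_j(\gamma(t))\big)_{0\le i,j\le3}.$$
On wedges of homogeneous forms, $\alpha$ can be non-zero only on multiples of $1\wedge f\wedge g\wedge h$ with the following degrees.

| degrees of $f,g,h$ | $\alpha(1\wedge f\wedge g\wedge h)$ |
|---|---|
| $1,1,2$ | $\big(f(u)g(v)-f(v)g(u)\big)\,\beta(h)$ |
| $1,1,3$ | $\lambda\big(f(u)g(v)-f(v)g(u)\big)\,h(u)$ |
| $1,2,2$ | $\lambda f(u)\big(g(u)\beta(h)-h(u)\beta(g)\big)$ |
| $1,2,3$ | $\lambda^2f(u)g(u)h(u)$ |

All four values lie in $Q_2$. The first changes sign when $u$ and $v$ are exchanged, and the others are divisible by $\lambda$. Hence $Q_{2,2}\subset\alpha(A_4)\subset Z$.

Apply Lemma 3.3 to $g\mapsto g(\gamma(t))\in\mathbb C[t]/t^4$ at all points with $\lambda\ne0$. It shows that $a\cdot r\mapsto\alpha(a)\beta(r)$ is well defined on $\overline M_4$. If $W$ is generating, we obtain
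$$Q_{2,2}\,\beta(R)\subset\alpha(A_4)\beta(R)=\alpha(A_4)\beta(W)\subset ZY .\tag{5}$$

Let $\Sigma$ be the span of the $s_{ij}$. The identity
$$2u_iu_jv_k=u_is_{jk}+u_js_{ik}-u_ks_{ij}$$
gives $Q_{3,1}=Q_{2,1}\Sigma$ and $Q_{3,2}=Q_{2,2}\Sigma$. We also have $Q_{3,3}=Q_{2,2}\beta(R_3)$. By (5), $Q_{3,2}$ and $Q_{3,3}$ lie in $ZY$. Since $s_{ij}-y_{ij}\in Q_{1,1}$, it follows that
$$Q_{3,1}\subset Q_{2,1}Y+Q_{3,2}\subset ZY .$$

The matrix $(s_{ij})$ has rank at most $2$, so $\delta$ vanishes for $\lambda=0$. Therefore $\delta\in Q_{3,1}+Q_{3,2}+Q_{3,3}\subset ZY$.

*Step 2: $\delta\notin ZY$.* Relabel the $y_{ij}$ and the $s_{ij}$ with $i\le j$ as $y_1,\dots,y_6$ and $s_1,\dots,s_6$. Let $D\in\mathbb C[X_1,\dots,X_6]$ be the generic symmetric $3\times3$ determinant, so that $\delta=D(y)$. Write $D=\sum X_aD_a$ with quadratic forms $D_a$.

Suppose that $\delta=\sum y_af_a$ with $f_a\in Z$. Then $\sum y_a(D_a(y)-f_a)=0$. The $y_a$ form a regular sequence, so there is a skew-symmetric matrix $(r_{ab})$ with entries in $Q_1$ such that
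$$D_a(y)-f_a=\sum_br_{ab}\,y_b .$$
Apply $\rho$ to this equation. Since $\rho(Q_1)=\Sigma$, we get $D_a(s)=\sum_bl_{ab}(s)\,s_b$ for a skew-symmetric matrix of linear forms $l_{ab}$.

The $s_a$ parametrize the irreducible cubic hypersurface $D=0$, so they satisfy no quadratic relation. Hence $D_a=\sum_bl_{ab}X_b$. This gives $D=\sum_{a,b}l_{ab}X_aX_b=0$, a contradiction. ∎

*Proof of Theorem 3.10.* For $d=3$, the subspace $W$ contains $R_0\oplus R_1$, is separating and is not generating.

For $d>3$, take its preimage under the map that sets $x_4,\dots,x_d$ equal to zero. This preimage contains the ideal $\langle x_4,\dots,x_d\rangle$, so it is again separating. The proof of Lemma 3.12, with $u,v\in\mathbb C^3\subset\mathbb C^d$, shows that it is not generating.

Proposition 3.6(1) with $n=4$ now provides $X$ and $o$ such that $\mathcal O_X(1)$ is $3$-very ample and $\mu_{4o}$ is not onto. Theorem 3.4 gives the non-vanishing. ∎

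**Remark.** Theorems 3.4 and 3.7 apply to $B=K_X$, but our examples are not canonically embedded. We do not know whether $p$-very ampleness is always sufficient for that particular bundle. For fixed $d\ge3$, we also do not determine all the values of $p$ for which it is insufficient.

## 4. Connections to catalecticant matrices

The *catalecticant matrix* $\operatorname{Cat}(a,b)$ is the matrix of the multiplication $R_a\otimes R_b\to R_{a+b}$, with entries viewed as linear forms in $\operatorname{Sym}(R_{a+b})$. Let $I_n(a,b)$ be the ideal of its $n\times n$ minors. These minors vanish on the variety of secant $(n-2)$-planes of the Veronese variety.

Extending questions of A.V. Geramita, C. Raicu conjectured the following statement [Ra]. It was known for binary forms and for small $n$, see [Pu, Ra]. For the zero sets of these ideals, see [BB].

**Theorem 4.1.** *Let $n\geq2$ and $e\ge2n-2$. Then*
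$$I_n(1,e-1)\subset I_n(2,e-2)\subset\dots\subset I_n(n-1,e-n+1),$$
*and the ideals $I_n(a,e-a)$ with $n-1\le a\le e-n+1$ are all equal.*

The proof rests on a degree bound for the minimal generators of the alternating polynomials that are homogeneous in each point. As in Proposition 3.2, we obtain it from the coinvariants by applying the sign idempotent. The computation is of Dedekind–Mertens type, and a closely related statement underlies T. McKay's propagation theorem [Mc].

Let $U\subset T$ be the span of the products $g(z_1)\cdots g(z_n)$ with $g\in R_1$.

**Lemma 4.2.** *For $b\ge n$ we have $\Lambda^nR_b=U\,\Lambda^nR_{b-1}$ in $S$.*

*Proof.* Let $\mathfrak c_j\subset S$ be the ideal generated by the products $g(z_1)\cdots g(z_j)$ with $g\in R_1$, and set $\mathfrak c_0=S$. Let $\mathfrak m_j$ be the ideal generated by the coordinates of $z_j$.

For $f,g\in R_1$, write $\prod_{i<j}(f+tg)(z_i)=\sum_{r=0}^{j-1}h_rt^r$ and set $h_{-1}=0$. The coefficients of $\prod_{i\le j}(f+tg)(z_i)$ lie in $\mathfrak c_j$. This means that
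$$f(z_j)h_r+g(z_j)h_{r-1}\in\mathfrak c_j .$$
By induction on $r$, we get $f(z_j)^{r+1}h_r\in\mathfrak c_j$. For $r=j-1$ this says that $f(z_j)^jg(z_1)\cdots g(z_{j-1})\in\mathfrak c_j$.

The powers $f^j$ span $R_j$, so $\mathfrak m_j^j\mathfrak c_{j-1}\subset\mathfrak c_j$. Therefore $\mathfrak m_1\mathfrak m_2^2\cdots\mathfrak m_n^n\subset\mathfrak c_n$. In multidegree $(b,\dots,b)$ this gives $R_b^{\otimes n}=U\,R_{b-1}^{\otimes n}$. Now apply $\mathbf e_\epsilon$, which commutes with multiplication by $U$. ∎

*Proof of Theorem 4.1.* Identify $\operatorname{Sym}^n(R_e)$ with $(R_e^{\otimes n})^{\mathcal S_n}$ by $h_1\cdots h_n\mapsto\sum_\sigma\prod_ih_i(z_{\sigma(i)})$. The minor of $\operatorname{Cat}(a,b)$ with rows $f_1,\dots,f_n$ and columns $g_1,\dots,g_n$ becomes
$$(f_1\wedge\dots\wedge f_n)(g_1\wedge\dots\wedge g_n).$$
So the minors span $(\Lambda^nR_a)(\Lambda^nR_b)$. For $b\ge n$, Lemma 4.2 gives
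$$(\Lambda^nR_a)(\Lambda^nR_b)=(\Lambda^nR_a)\,U\,(\Lambda^nR_{b-1})\subset(\Lambda^nR_{a+1})(\Lambda^nR_{b-1}).$$
Thus $I_n(a,b)\subset I_n(a+1,b-1)$ whenever $b\ge n$. By transposition, the reverse inclusion holds whenever $a+1\ge n$. Both assertions follow. ∎
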